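\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Conj}[Thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\ee}{\mathbf e}
\newcommand{\UU}{\mathrm U}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SSS}{\mathrm S}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\diag}{diag}

\title{Amenability for unitary groups of $C^*$-algebras of stable rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a unital $C^*$-algebra of stable rank one is nuclear if and only if its unitary group is amenable in the norm topology. For this class, this settles the norm part of a conjecture of Alekseev, Schmidt and Thom. Simplicity, $\mc Z$-stability, the UCT and classification play no role. If $A$ has finite stable rank $r$, the same equivalence holds for $M_n(A)$ whenever $n\ge 2r-1$. Both results follow from a criterion for arbitrary nuclear $C^*$-algebras in terms of the growth of exponential length.
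\end{abstract}

\maketitle

\section{Introduction}

Nuclearity is the form that amenability takes for $C^*$-algebras, and one would like to recognize it as amenability of a group. A topological group is called amenable if its bounded right uniformly continuous functions carry a left invariant mean. By work of de la Harpe and Paterson \cite{dlH,Pat}, a unital $C^*$-algebra $A$ is nuclear exactly if $\UU(A)$ is amenable in the weak topology. Amenability in the norm topology, first studied by Ng \cite{Ng}, is much more demanding. Besides nuclearity it forces the \emph{QTS property}: every non-zero quotient of $A$ has a tracial state. Alekseev, Schmidt and Thom proposed that there is no further obstruction.

\begin{Conj}[\cite{AST}]\label{conj}
For a separable unital $C^*$-algebra $A$ the following are equivalent:
\begin{enumerate}
\item[$(i)$] $A$ is nuclear and has the QTS property,
\item[$(ii)$] $A$ is symmetrically amenable,
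\item[$(iii)$] $A$ is strongly amenable,
\item[$(iv)$] $\UU(A)$ is amenable in the norm topology.
\end{enumerate}
\end{Conj}

Their list had a fifth item, skew-amenability in the weak topology, which Ozawa showed to be strictly weaker \cite{Oz2}. By \cite{AST,Oz1} one has $(iv)\Rightarrow(iii)\Rightarrow(ii)\Leftrightarrow(i)$, so the problem is $(i)\Rightarrow(iv)$. This implication is proved in \cite{AST} for inductive limits of one-dimensional noncommutative CW-complexes, using the amenability of path groups \cite{MM,Pes}. Through classification, this covers the simple, stably finite, nuclear, $\mc Z$-stable UCT algebras with torsion-free $K_0$. Ozawa \cite{Oz2} treated all simple, finite, nuclear, $\mc Z$-stable algebras, but in the uniform $2$-norm, and suggested that the norm statement might need a regularity assumption.

All algebras just mentioned have stable rank one, that is, their invertible elements are dense. We show that this property alone is enough.

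\begin{Thm}\label{main}
Let $A$ be a unital $C^*$-algebra of stable rank one. Then $\UU(A)$ is amenable in the norm topology if and only if $A$ is nuclear. In particular, Conjecture~\ref{conj} holds for $A$.

More generally, if $A$ has finite stable rank $r$ and $n\geq 2r-1$, then $\UU(M_n(A))$ is amenable in the norm topology if and only if $A$ is nuclear.
\end{Thm}

The theorem reaches well beyond the classifiable algebras. It applies, for example, to the crossed product of every free minimal action of $\mathbb Z^d$, whatever its mean dimension; see Section~\ref{exrem}.

Stable rank enters at only one point. For a path $\gamma$ in $\UU(A)$, let $|\gamma|$ be the infimum of the lengths of the paths homotopic to $\gamma$ with fixed endpoints. On the universal cover of the identity component $\UU_0(A)$, this is a conjugation invariant version of exponential length. Write $\ee(h)$ for the path $t\mapsto e^{ith}$, $0\le t\le1$. Let $A_0$ be the space of self-adjoint elements on which all bounded traces vanish. We say that $A$ has \emph{sublinear growth} if for every finite set $\mc H\subset A_0$
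\[
\lim_{L\to\infty}\frac1L\max\{|\ee(h_1)\cdots\ee(h_L)| : h_1,\dots,h_L\in\mc H\}=0 .
\]

\begin{Thm}\label{criterion}
Let $A$ be a separable unital $C^*$-algebra with sublinear growth. Then $\UU_0(A)$ is amenable in the norm topology if and only if $A$ is nuclear and has the QTS property.
\end{Thm}

\begin{Thm}\label{growth}
If $A$ is unital, exact and of stable rank $r<\infty$, then $M_n(A)$ has sublinear growth for all $n\ge 2r-1$.
\end{Thm}

Here is the idea behind Theorem~\ref{criterion}. Gaussian constructions give random unitaries whose law is almost invariant, except on rare events. The operator norm does not forgive rare events, since some state of $A$ may always witness one. We show that these errors lie in an ideal on which a free group acts amenably. We then show that errors in such an ideal can be removed if long words can be shortened.

Several ideas are borrowed. Spreading a translation over many conjugation invariant steps goes back to \cite{MM}. Approximate diagonals were combined with semicircular elements in \cite{Oz2}. Our norm estimates use Powers' averaging \cite{Pow}, and the suppression of crossings as in \cite{BBH}. The amenability of the error ideal is a $C^*$-relative of solid ergodicity \cite{CI}, and its proof uses normalized derivations in the manner of \cite{Pet,OP}. Our towers combine the marker lemma with the selection of ends \cite{Ada}; compare \cite{GWY}. Theorem~\ref{growth} rests on Schur's algorithm and on Haagerup's theorem on quasitraces \cite{Haa}.

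\section{Notions of amenability}

From now on all unitary groups carry the norm topology, and $\mc U$ is a free ultrafilter on $\mathbb N$. Recall from \cite{CP} that $A_0$ is the closed real span of the elements $x^*x-xx^*$, and that a self-adjoint $b$ has distance $\sup_\tau|\tau(b)|$ from $A_0$. Here and below $\tau$ runs over the tracial states. Let $\SSS(A)$ be the closed group generated by $e^{iA_0}$. We use the same notation for non-unital algebras. The standard permanence properties of amenable groups, listed in \cite[Section 2.3]{AST}, are used freely.

\subsection{F\o lner sets and sections}

Let $A$ be separable and unital, and fix a finite family $(h_s)_{s\in S}$ in $A_0$. Let $\Gamma$ be the free group on $S$ and define $\pi\colon\Gamma\to\UU(A)$ by $\pi(s)=e^{ih_s}$. Let $T$ be the Cayley tree, viewed as a geodesic metric space, and let $x_s\colon[0,1]\to T$ be the edge from $e$ to $s$.

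A \emph{$\Gamma$-algebra} is a unital $C^*$-algebra $\mc D$ with an action $\sigma$ of $\Gamma$ and a unital homomorphism from $A$ to its fixed points. A \emph{section} in $\mc D$ is a continuous map $F\colon T\to\UU(\mc D)$ with
\[
F(\gamma x)=\pi(\gamma)\sigma_\gamma(F(x)).
\]
An example is $w(\gamma x_s(t))=\pi(\gamma)e^{ith_s}$. A section is \emph{admissible} if it is homotopic to $w$ through sections. Sections and their homotopies are uniformly continuous. We put
\[
\osc(F)=\sup\{\|F(x)-F(x')\| : d(x,x')\le1\}.
\]
A section amounts to a unitary $u=F(e)$ together with arbitrary paths $F\circ x_s$ from $u$ to $\pi(s)\sigma_s(u)$. Admissibility is preserved when these paths are deformed with fixed endpoints. By the homotopy lifting property, admissible sections lift along surjections of $\Gamma$-algebras.

Given probability measure preserving actions $\Gamma\curvearrowright\Omega_n$ and quotients $A_n$ of $A$, we form the $\Gamma$-algebra
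\[
\mc B(\Omega_n,A_n)=\prod_n L^\infty(\Omega_n,A_n)\Big/\Big\{(a_n):\lim_{\mc U}\int\|a_n\|=0\Big\}.
\]
Its elements have representatives with finite range. By a diagonal argument, countably many norm conditions that can be met approximately in its unit ball can be met exactly. After taking a product, we always assume that the profinite completion $\hat\Gamma$ is a factor of each $\Omega_n$. Thus $C(\hat\Gamma)$ lies in the center.

\begin{Lemma}\label{folner}
Suppose that for every family $(h_s)$ and every $\eta>0$ some $\mc B(\Omega_n,A)$ has an admissible section with $\osc(F)\le\eta$. Then $\UU_0(A)$ is amenable.
\end{Lemma}

\begin{proof}
Represent $F(e)$ by functions $u_n\colon\Omega_n\to\UU_0(A)$. With probability tending to $1$ along $\mc U$, we have $\|e^{ih_s}\sigma_s(u_n)-u_n\|\le2\eta$. The functions $u_n$ and $\sigma_s(u_n)$ have the same law. A limit of such laws is an $\SSS(A)$-invariant mean on the bounded uniformly continuous functions on $\UU_0(A)$. The group $\UU_0(A)/\SSS(A)$ is abelian and acts on the compact convex set of these means, so it fixes one of them.
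\end{proof}

\subsection{Amenable ideals}

An \emph{orientation} in a $\Gamma$-algebra is a family of positive contractions $p(a)$, indexed by the directed edges of $T$, such that $\sigma_\gamma(p(a))=p(\gamma a)$ and $p(a)+p(\bar a)=1$. Here $\bar a$ is the reversed edge. Let $\out(p)$ be the sum of $p(a)$ over the edges leaving $e$. If $\out(p)\le1$, one should think of $p(a)$ as the mass that a probability measure on $T\cup\partial T$ puts beyond $a$.

\begin{Def}
An invariant ideal $J$ of a $\Gamma$-algebra $\mc D$ is \emph{amenable} if for every finite $\mc F\subset\mc D$, every $f\in J$ and every $\eps>0$ there is an orientation in $\mc D$ with
\begin{equation}\label{orient}
\|[p(x_s),b]\|\le\eps\quad(s\in S,\ b\in\mc F),\qquad f^*(\out(p)-1)f\le\eps .
\end{equation}
\end{Def}

\begin{Thm}\label{lifting}
There is an absolute constant $C_0$ with the following property. Assume that $A$ has sublinear growth. Let $\mc D\subset\mc B=\mc B(\Omega_n,A_n)$ be a $\Gamma$-subalgebra and $J\subset\mc D$ an amenable ideal. If $\mc D$ has an admissible section whose image in $\mc D/J$ has oscillation at most $\eta>0$, then $\mc B$ has an admissible section with oscillation at most $C_0\eta$.
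\end{Thm}

We need two geometric lemmas. Put $|x|=d(e,x)$. For $r\le|x|$, let $x[r]$ be the point of $[e,x]$ at distance $\max(r,0)$ from $e$.

\begin{Lemma}\label{sweep}
For $R\ge4$ there is a Lipschitz self-map $\Psi$ of $T\times[0,1]$, fixing $T\times\{0,1\}$ pointwise, with the following property. Let $H$ be a map from $T\times[0,1]$ to a normed space with modulus of continuity $m$. If $H(\cdot,0)$ and $H(\cdot,1)$ have oscillation at most $\delta$ on the ball $B(x,\rho+2R+1)$, then each $H\circ\Psi(\cdot,t)$ has oscillation at most $16\delta+4m(4/R)$ on $B(x,\rho)$.
\end{Lemma}

\begin{proof}
Each row of the table
\[
\begin{matrix}
(0,0)&(\frac14,0)&(\frac12,0)&(\frac34,0)&(1,0)\\
(0,0)&(0,0)&(0,0)&(0,0)&(1,0)\\
(0,0)&(0,1)&(0,1)&(0,0)&(1,0)\\
(0,0)&(0,1)&(1,1)&(1,0)&(1,0)\\
(0,1)&(0,1)&(1,1)&(1,1)&(1,1)\\
(0,1)&(\frac14,1)&(\frac12,1)&(\frac34,1)&(1,1)
\end{matrix}
\]
lists the values at $0,\frac14,\frac12,\frac34,1$ of a piecewise linear curve. Interpolating linearly between consecutive rows gives a homotopy $\psi_t=(\psi_t^1,\psi_t^2)$. Extend it by $\psi_t(r+1)=\psi_t(r)+(1,0)$. Each linear piece of $\psi_t$ has speed at most $4$, and is either vertical or horizontal at height $0$ or $1$. Consider the map
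\[
(x,t)\mapsto\big(x[R\psi^1_t(|x|/R)-R],\ \psi_t^2(|x|/R)\big),
\]
which moves $x$ by at most $2R$. To obtain $\Psi$, precede and follow it by the homotopy $x\mapsto x[|x|-tR]$ and its reverse, at heights $0$ and $1$. A geodesic of length at most $1$ splits into at most four pieces. Each is sent to a horizontal geodesic of length at most $4$ at height $0$ or $1$, or to a vertical segment of length at most $4/R$.
\end{proof}

\begin{Lemma}\label{towers}
Let $Z$ be a compact $\Gamma$-space with an equivariant map to $\hat\Gamma$. Let $p$ be an orientation in $C(Z)$ with $\out(p)\le1$, and let $\eps>0$. There are $t_0,\dots,t_{11}\in C_c(T\times Z,[0,1])$, all $\eps$-Lipschitz in the first variable, such that:
\begin{enumerate}
\item for each $j$, the translates $\gamma t_j$ under the diagonal action are pairwise orthogonal;
\item for each $(x,y)$, some $\gamma t_j(\cdot,y)$ equals $1$ on $B(x,1/\eps)$.
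\end{enumerate}
\end{Lemma}

\begin{proof}
Let $R$ be a large integer. We first construct an equivariant family $(f_i)$ in $C_c(T\times Z,[0,1])$, indexed by a free $\Gamma$-set with finitely many orbits. The $f_i$ will be $1/R$-Lipschitz in $x$, at most $12$ of them will be non-zero at each point, and $\max_if_i\ge1/2$.

Choose a finite quotient $Q$ of $\Gamma$ in which no non-trivial element of length at most $R$ dies, and order $Q$. Each $y\in Z$ has an image $\bar y\in Q$ and gives the vertex $\gamma$ the color $\gamma^{-1}\bar y$. On a bi-infinite geodesic, go through the colors in order, and call a vertex a \emph{marker} if no earlier marker lies within distance $R$. Markers are more than $R$ apart, and every vertex is within $R$ of one. Being a marker depends only on the colors along the geodesic within distance $L=R|Q|$.

Fix $y$. By induction from $\out(p)\le1$, the values of $p$ do not increase along a geodesic. Moreover, they sum to at most $1$ over any set of edges that point away from a given point and of which no two lie on one ray from that point.

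The first indices are the directed geodesic segments $i=(v_0,\dots,v_{2L})$. If $v_L$ is a marker on $i$ and $v_0\in[x,v_{2L}]$, put
\[
f_i(x,y)=\phi\big(p(v_{2L-1},v_{2L})(y)\big)\,\lambda\big(d(x,v_0)\big),
\]
and put $f_i(x,y)=0$ otherwise. Here $\phi$ and $\lambda$ are piecewise linear. The function $\phi$ is $0$ up to $2/5$ and $1$ from $1/2$ on. The function $\lambda$ is $0$ at $0$, is $1$ on $[R,4R]$, and is $0$ from $5R$ on. The segments with $f_i(x,y)\neq0$ lie on at most two rays from $x$, so there are at most $10$ of them.

If an edge pointing away from $x$, at distance at least $D_0=2L+4R+1$, has $p\ge1/2$, then some $f_i(x,y)$ equals $1$. Of any two points at distance at least $2D_0+3$, one has this property, as one sees from an edge in the middle. Hence, for fixed $y$, the function
\[
b(v,y)=1-\min_{d(x,v)\le1}\max_if_i(x,y)
\]
on vertices has support of diameter at most $D=2D_0+5$. Let $B(y)$ be its total mass and, if $B(y)>0$, let $c(y)\in T$ be its barycenter. Both are continuous on the open set $\{B>0\}$. The remaining indices are the vertices $v$, with
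\[
f_v(x,y)=\min(1,2B(y))\,\big(1-d(c(y),v)\big)_+\,\lambda'(d(x,v)).
\]
Here $\lambda'$ is $1$ on $[0,D+2]$ and then falls to $0$ with slope $1/R$. Since $f_v$ is bounded by twice a finite sum of functions $b(v',\cdot)$, it extends continuously by $0$ to $\{B=0\}$. At most two $f_v$ are non-zero at a point. If all $f_i(x,y)$ of the first kind are below $1/2$, then some $f_v(x,y)$ is at least $1/2$. This completes the family.

For a finite non-empty set $I$ of indices, put $g_I=(\min_{i\in I}f_i-\max_{i\notin I}f_i)_+$. Functions $g_I$ with the same $|I|$ are orthogonal, and $\sum_Ig_I=\max_if_i$. So at each point some $g_I$ is at least $1/24$. Since $\Gamma$ is torsion-free, it acts freely on the sets $I$, and only finitely many orbits have $g_I\ne0$. Let $t_j$ be the sum of $\min(1,48g_I)$ over orbit representatives with $|I|=j+1$, and take $R\ge96/\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}]
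Let $F$ be the given section. Let $\mc D_0\subset\mc D$ be a separable $\Gamma$-subalgebra containing the values of a homotopy from $w$ to $F$.

\emph{Step 1: a central orientation.} Take $\chi$ far out in a quasicentral, approximately invariant approximate unit of $J\cap\mc D_0$. Choose orientations $p^1,\dots,p^K$ successively by \eqref{orient}, with $f=\chi^{1/2}$. Arrange that on a large ball of $T$ the values of each almost commute with $\chi$, with a given finite subset of $\mc D_0$, and with the values of its predecessors. On this ball, the values of the average of the $p^k$ commute with each other up to about $2/K$.

A diagonal argument now gives in $\mc B$ an orientation $p$ and an invariant positive contraction $\chi$. They commute with each other and with $\mc D_0$, and they satisfy $\chi(\out(p)-1)\le0$ and $\chi f=f$ for $f\in J\cap\mc D_0$. Together with $C(\hat\Gamma)$ they generate an algebra $C(Y)$, which is central in $\mc E=C^*(\mc D_0,C(Y))$. Norms in $\mc E$ are suprema of norms in the fibers over $y\in Y$. If $\chi(y)<1$, then $J\cap\mc D_0$ vanishes in the fiber, so there $F$ has oscillation at most $\eta$.

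\emph{Step 2: shortening $w$.} By sublinear growth there is $L$ such that the restriction of $w$ to any edge path of length $L$ is homotopic, with fixed endpoints, to a path of length at most $\eta L$. Up to left translation there are finitely many such restrictions. Deform $w$ to the map $x\mapsto w(x[|x|-L])$. For $jL\le|x|\le(j+1)L$ and $j\ge1$, this map runs through the restriction of $w$ between $x[(j-1)L]$ and $x[jL]$. Deform each such path to a short one of constant speed. We obtain a uniformly continuous, non-equivariant homotopy from $w$ to an $\eta$-Lipschitz map $w'\colon T\to\UU(A)$.

\emph{Step 3: patching.} Apply Lemma~\ref{towers} to $Z=\{\chi\ge1/2\}$, with $\eps\le1$ to be chosen. Multiply the $t_j$ by $(2\chi-1)_+$ and view them as maps $T\to C(Y)$. We define admissible sections $F_0=F,F_1,\dots,F_{12}$ in $\mc E$.

Given $F_j$, join it to $w'$ through $w$. Let $G_j$ be this homotopy reparametrized by Lemma~\ref{sweep}, with $R_j$ so large that the term $4m(4/R_j)$ is at most $\eta$. Substituting central elements for the time parameter, put
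\[
F_{j+1}(x)=F_j(x)+\sum_{\gamma}\pi(\gamma)\sigma_\gamma\Big(G_j\big(\gamma^{-1}x,t_j(\gamma^{-1}x)\big)-F_j(\gamma^{-1}x)\Big).
\]
In each fiber at most one summand is non-zero, so $F_{j+1}$ is a section. Scaling $t_j$ gives a homotopy to $F_j$.

Since the $t_j$ are $1$-Lipschitz, all these homotopies have moduli of continuity that do not depend on the $t_j$. So we may fix all $R_j$ first and choose $\eps$ afterwards. For small $\eps$, in every fiber, the oscillation of $F_{j+1}$ on $B(x,\rho)$ is at most $18$ times the maximum of $\eta$ and the oscillation of $F_j$ on $B(x,\rho+2R_j+1)$. We also require $1/\eps\ge1+\sum_j(2R_j+1)$.

If $\chi(y)<1$, it follows that $F_{12}$ has oscillation at most $18^{12}\eta$ in the fiber over $y$. If $\chi(y)=1$ and $x\in T$, then for some $j$ the section $F_{j+1}$ agrees on $B(x,1/\eps)$, in this fiber, with a translate of $w'$. The same bound for $F_{12}$ follows on $B(x,1)$. Thus $C_0=18^{12}$ works.
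\end{proof}

\subsection{Constructions with unitaries}

Let $\mc M$ be a finite von Neumann algebra. By Handelman \cite{Han}, the natural map $\pi_1(\UU(\mc M))\to K_0(\mc M)$ is an isomorphism. The center-valued trace is injective on $K_0(\mc M)$. So a loop is null-homotopic once its de la Harpe--Skandalis determinant \cite{HS} with respect to this trace vanishes.

\begin{Lemma}\label{loops}
\begin{enumerate}
\item A product of paths $\ee(h)$, with $h\in\mc M$ of center-valued trace zero, is homotopic with fixed endpoints to $\ee(a)\ee(2\pi p)\ee(-2\pi q)$, where $\|a\|\le\pi$ and $p,q\in\mc M$ are projections.
\item For $\Lambda,\eta>0$ there is $m$ with the following property. Let $\gamma$ be a $\Lambda$-Lipschitz loop at $1$ in $\SU(j)$, for any $j$. Then there are maps $k_1,\dots,k_m$ from $[0,1]$ to the self-adjoint matrices of norm at most $m$, affine on each $[i/m,(i+1)/m]$ and zero at $0$ and $1$, such that $\|\gamma(t)\prod_le^{ik_l(t)}-1\|\le\eta$ for all $t$.
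\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Write the endpoint as $e^{ia}$ with $\|a\|\le\pi$. The product differs from $\ee(a)$ by a loop whose $K_0$-class has center-valued trace of norm at most $1/2$. This class is a difference of classes of projections in $\mc M$.

(2) A sequence of counterexamples defines a loop in $\UU(\prod_mM_{j_m})$ with trivial class, which is therefore null-homotopic. Its inverse is then a finite product of exponentials of based self-adjoint loops. Piecewise linear approximation gives a contradiction for large $m$.
\end{proof}

\begin{Lemma}\label{telescope}
Let $c$ be a $C^2$ path of unitaries with $c(0)=1$, and let $v_1,\dots,v_M$ be unitaries. Put $c_j=c(1-j/M)$, $R_j=-ic'(1-j/M)c_j^*$ and $w_j=v_1\cdots v_j$. If $\|\sum_{j\le K}w_{j-1}R_jw_{j-1}^*\|\le\delta M$ for all $K\le M$, then
\[
\Big\|c(1)\prod_{j=1}^Mc_j^*v_jc_j-w_M\Big\|\le C(\delta+1/M),
\]
where $C$ depends only on bounds for $c'$ and $c''$.
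\end{Lemma}

\begin{proof}
The first term equals $\big(\prod_jw_{j-1}c_{j-1}c_j^*w_{j-1}^*\big)w_M$, and $c_{j-1}c_j^*=1+iR_j/M+O(M^{-2})$. Write the difference between the bracket and $1$ as a telescoping sum, and sum by parts.
\end{proof}

\begin{Lemma}\label{compress}
Let $B\subset B(H)$ be unital and nuclear, let $\mc K\subset B$ be compact, and let $\eps>0$. There is a normal, finite rank, unital completely positive map $\kappa\colon B(H)\to B$ such that $\|\kappa(bx)-b\kappa(x)\|$ and $\|\kappa(xb)-\kappa(x)b\|$ are at most $\eps\|x\|$ for all $b\in\mc K$ and $x\in B(H)$.
\end{Lemma}

\begin{proof}
Approximate the identity on $b$, $b^*b$ and $bb^*$ by a map factoring through a matrix algebra. The first factor may be replaced by a normal map on $B(H)$ \cite[Section 1.6]{BO}. Now apply the Schwarz inequality.
\end{proof}

\section{Proof of the main theorem}

\subsection{Stable rank and sublinear growth}

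In this subsection $A$ has stable rank $r$ and $n\ge2r-1$. We use two facts from \cite{Ri1}. Left invertible columns are dense in $A^m$ for $m\ge r$. For $m\ge r+1$, each of them is the first column of an invertible matrix. By Gram--Schmidt, a column of $A^m$ that is an isometry is then the first column of a unitary. By induction on $m$, right invertible $m\times n$ matrices are dense if $n-m+1\ge r$.

Let $\Sigma$ be the quarter circle from $-1$ to $-i$. Let $U=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ be a unitary on $A^n\oplus A^m$ such that $1-zd$ is invertible for $z\in\Sigma$. Its \emph{transfer function}
\[
f_U(z)=a+zb(1-zd)^{-1}c,\qquad z\in\Sigma,
\]
is a path in $\UU(M_n(A))$. It is characterized as follows: $y=f_U(z)x$ if $U(x,z\xi)=(y,\xi)$ for some $\xi\in A^m$.

\begin{Lemma}\label{schur}
We have $|f_U|\le3\pi m$.
\end{Lemma}

\begin{proof}
We use induction on $m$, the case $m=0$ being trivial. A small perturbation of $U$ changes $|f_U|$ arbitrarily little. A small perturbation of $c$ extends by Gram--Schmidt to one of $U$, at the cost of multiplying $c$ on the right by an invertible upper triangular matrix. Unitary changes of basis in $A^m$, and in the domain copy of $A^n$, do not affect $|f_U|$.

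We claim that by these moves we can arrange $ce_1=e_1\gamma$ with $\gamma$ positive and invertible. If $m\ge r+1$, make $ce_1$ left invertible and change the basis of $A^m$. If $m\le r$, make $c$ right invertible and solve $cx=e_1$. Then $x$ is left invertible, and $x|x|^{-1}$ is the first column of a unitary, because either $n\ge r+1$ or $n=r=m=1$. Change the basis of $A^n$ accordingly.

Put $v=ae_1\in A^n$. Then $\gamma=(1-v^*v)^{1/2}$ and $\|v\|<1$. The unitary
\[
V=\begin{pmatrix}v&(1-vv^*)^{1/2}\\ \gamma&-v^*\end{pmatrix}\colon A\oplus A^n\to A^n\oplus A
\]
gives a factorization $U=(V\oplus1_{m-1})(1\oplus U_1)$, where $U_1$ is a unitary on $A^n\oplus A^{m-1}$. The corner $d_1$ of $U_1$ is a corner of the contraction $d$. An approximate eigenvector of $d_1$ for a unimodular eigenvalue is therefore one of $d$. So $1-zd_1$ is invertible on $\Sigma$.

Suppose $U(x,z\xi)=(y,\xi)$. Write $x=(x_1,x')$, and let $\xi_1$ be the first entry of $\xi$. Then $(y,\xi_1)=V(x_1,y')$ with $y'=f_{U_1}(z)(x',z\xi_1)$. So $y'=u(z)(\xi_1,x')$ for a unitary path $u$ with $|u|\le|f_{U_1}|+\pi/2$. Solving for $x_1$ and $y$ gives
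\[
\begin{pmatrix}x_1\\y\end{pmatrix}=\begin{pmatrix}\gamma^{-1}&\gamma^{-1}v^*\\ v\gamma^{-1}&(1-vv^*)^{-1/2}\end{pmatrix}\begin{pmatrix}\xi_1\\y'\end{pmatrix}.
\]
This matrix is positive and invertible. Adding the identity on $x'$, we get a positive invertible $g=(g_{kl})\in M_2(M_n(A))$ with $f_U(g_{11}+g_{12}u)=g_{21}+g_{22}u$. Hence
\[
(1+u^*f_U)(g_{11}+g_{12}u)=\begin{pmatrix}1&u^*\end{pmatrix}g\begin{pmatrix}1\\u\end{pmatrix}
\]
is invertible. The factor $g_{11}+g_{12}u$ is invertible because $\|g_{11}^{-1}g_{12}\|=\|v\|<1$. So $-1$ is never in the spectrum of $u^*f_U$, and $f_U=ue^{ik}$ with $k$ continuous and $\|k\|<\pi$. Therefore $|f_U|\le|u|+2\pi\le3\pi(m-1)+5\pi/2$.
\end{proof}

\begin{Lemma}\label{rank}
Let $b_1,\dots,b_L\in M_n(A)$ be positive contractions. Suppose that $\diag(b_t)$ lies in the hereditary subalgebra generated by $y^*y$, where $y$ is an $m\times nL$ matrix over $A$. Then $|\ee(b_1)\cdots\ee(b_L)|\le3\pi m$.
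\end{Lemma}

\begin{proof}
Put $\rho_t=\tan(\pi/4-b_t/2)$ and $s_t=(1-\rho_t^2)^{1/2}$. The unitary $U_t=\left(\begin{smallmatrix}\rho_t&-s_t\\s_t&\rho_t\end{smallmatrix}\right)$ has transfer function $(\rho_t-z)(1-z\rho_t)^{-1}$, which is homotopic to $\ee(b_t)$ with fixed endpoints. Let $U_t$ act on the summands $0$ and $t$ of $(A^n)^{L+1}$, and put $U=U_1\cdots U_L$. The corner $d$ of $U$ is triangular with diagonal $(\rho_t)$, and $f_U=f_{U_1}\cdots f_{U_L}$.

The element $U-1$ lies in the hereditary subalgebra generated by $1_n\oplus y^*y$. Let $y=v|y|$ be the polar decomposition. Then $1+(1\oplus v)(U-1)(1\oplus v)^*$ is a unitary matrix over $A$ of size $n+m$ with the same transfer function. Apply Lemma~\ref{schur}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Put $D=M_n(A)$. We use the following comparison principle. If $g$ is a positive matrix over $D$ with $d_\tau(g)<m$ for all $\tau$, and $\eps>0$, then for some $N$ we have $(g-\eps)_+\otimes1_N=y^*y$, where $y$ has $Nm$ rows over $D$. This follows from \cite[Proposition 2.1]{OPR}, since lower semicontinuous dimension functions come from quasitraces \cite{BH} and these are traces \cite{Haa}.

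Let $\gamma$ be a product of paths $\ee(h)$ with $h\in D_0$, and let $\mc M$ be the finite summand of $D^{**}$. By Lemma~\ref{loops}, $\gamma$ is homotopic in $\UU(\mc M)$ to a path of length at most $5\pi$. Subdivide the homotopy by a fine grid with $R$ squares, and label each grid edge by the logarithm of its increment. The labels along $\gamma$ can be taken in $D$. By Kaplansky's theorem, approximate the other labels strongly by self-adjoint elements of $D$ of no larger norm. The product around the $l$-th square then becomes $\ee(b_l)$, with $\|b_l\|\le1$ and $b_l\to0$ strongly in $\mc M$. The product around the outer boundary is a product of conjugates of these. After conjugating the $b_l$, we obtain a net of decompositions
\[
\gamma=\gamma'\,\ee(b_1)\cdots\ee(b_R),\qquad|\gamma'|\le5\pi,
\]
in the universal cover of $\UU_0(D)$. Here $R$ is fixed and $\tau(b_l^2)\to0$ for each $\tau$.

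Let $\eps=1/R$. By the Hahn--Banach theorem there are $m$ such decompositions, with repetitions allowed, for which the total sum of all $\tau(b_l^2)$ is below $m\eps^2$ for every $\tau$. The direct sum $g$ of the corresponding elements $(|b_l|-\eps)_+$ satisfies $d_\tau(g)<m$. Hence, for some $N$, the direct sum of $N$ copies of all $(|b_l|-2\eps)_+$ has the form $y^*y$, where $y$ has $Nm$ rows over $D$.

Now fix $\mc H$ and $L$, and consider a product of $K$ words of length $L$. For each word $\gamma$ that occurs, group its occurrences into batches of size $Nm$, and within a batch use each of the $m$ decompositions $N$ times. Incomplete batches contribute at most a constant $C'$, independent of $K$, to the length. Split each $\ee(b_l)$ into $\ee((b_l-2\eps)_+)$, $\ee((-b_l-2\eps)_+)^{-1}$ and a factor of length at most $2\eps$.

Factors can be moved past each other at the cost of conjugating them. Conjugation affects neither lengths nor the hypothesis of Lemma~\ref{rank}. So the product equals $\alpha\beta_+\beta_-^{-1}$, where $|\alpha|\le(5\pi+2)K+C'$ and $|\beta_\pm|\le3\pi nK$. The upper limit in the definition of sublinear growth is thus at most $(5\pi+2+6\pi n)/L$, and $L$ was arbitrary.
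\end{proof}

\subsection{Subhomogeneous quotients}

For the rest of this section, except in the final proof of Theorem~\ref{main}, $A$ is separable, unital and nuclear and has the QTS property. Let $I_k$ be the intersection of the kernels of the representations of dimension at most $k$, with $I_0=A$. The Gaussian construction below works only in large dimensions, so we treat the subhomogeneous algebras $A/I_k$ first.

\begin{Prop}\label{subhom}
If $B$ is separable and subhomogeneous, then $\SSS(B)$ is amenable.
\end{Prop}

\begin{proof}
\emph{The case $B=C(X,M_q)$, with $X$ a cube in $\mathbb R^d$ and $q\geq2$.} We show that the translations by $e^{ih_s}$ almost preserve the law of a random element of $\SSS(B)$, for finitely many linear maps $h_s$ from $\mathbb R^d$ to the traceless self-adjoint matrices.

Let $(\phi_a)$ be the piecewise multilinear partition of unity of a grid of mesh $M^{-2}$ with nodes $a$. Let $Z_{j,a}$, $1\le j\le M$, be independent and uniformly distributed on the Euclidean unit sphere of traceless self-adjoint matrices. Put $v_j=\exp(i\sum_a\phi_aZ_{j,a})$ and $w_j=v_1\cdots v_j$.

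By Schur's lemma, $\mathbb E\,v_j(x)hv_j(x)^*=\lambda(x)h$ for traceless $h$. The number $\lambda(x)$ is below $1$ and depends continuously on the at most $2^d$ non-zero weights $\phi_a(x)$. So $\lambda(x)\le\lambda_0<1$, independently of $x$ and $M$. At each $x$, the terms $w_jh_sw_j^*-\lambda w_{j-1}h_sw_{j-1}^*$ are bounded martingale differences. By Azuma's inequality, for fixed $\delta>0$, the estimate
\[
\max_{K\le M}\Big\|\sum_{j\le K}w_{j-1}h_sw_{j-1}^*(x)\Big\|\le\delta M
\]
fails with probability exponentially small in $M$. These sums are $O(M^4)$-Lipschitz in $x$. A union bound over a net of polynomial size shows that, with probability tending to $1$, the estimate holds for all $x$ with $2\delta$ in place of $\delta$.

Put $c_j=e^{i(1-j/M)h_s}$ and replace $Z_{j,a}$ by $c_j(a)^*Z_{j,a}c_j(a)$. This preserves the joint law and turns $v_j$ into $c_j^*v_jc_j+O(M^{-2})$. By Lemma~\ref{telescope}, the new product $w_M'$ satisfies $\|e^{ih_s}w_M'-w_M\|=O(\delta+1/M)$ with high probability.

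\emph{The case $B=C_0(X,M_q)$.} Finitely many elements of $B_0$ define a based map from the one-point compactification of $X$ to a cube. They are pullbacks of linear maps. Pulling back $w_M(\cdot)w_M(0)^{-1}$ gives almost invariant measures on $\SSS(B)$, so this group is amenable.

\emph{The general case.} For an ideal $J$, an element of $\SSS(J)$ near $1$ has a traceless logarithm, because its determinant is $1$ in every irreducible representation. So $\SSS(J)$ is a connected Banach--Lie group with Lie algebra $J_0$. By Zorn's lemma there is an ideal $J$ that is maximal with $\SSS(J)$ amenable. If $J\ne B$, there is an ideal $J'\supsetneq J$ with $J'/J\cong C_0(X,M_q)$. The sequence $0\to J_0\to J'_0\to(J'/J)_0\to0$ is exact, so $\SSS(J')/\SSS(J)$ is a covering group of $\SSS(J'/J)$. It is a central extension and hence amenable. Then $\SSS(J')$ is amenable, a contradiction.
\end{proof}

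This proof gives no control of homotopies as $k\to\infty$. We gain such control at the price of rare errors, which Theorem~\ref{lifting} then removes.

\begin{Lemma}\label{select}
Let $B$ be unital and subhomogeneous, and let $\mc V$ be a finite product of closed balls about $0$ in $B_{sa}$ or $B_0$. Let $g_1,\dots,g_m\colon\mc V\to B$ be polynomials over $B$ in exponentials $e^{i\ell}$, where the $\ell$ are real linear combinations of the variables. Suppose that in each irreducible representation $\rho$, the inequalities $\|g_i\|\le\eta$ have a common solution in the corresponding balls of $\rho(B)$. Then for $\eps>0$ there is a finitely supported random $v\in\mc V$ such that, for each irreducible $\rho$,
\[
\mathbb P\big(\max_i\|\rho(g_i(v))\|>\eta+\eps\big)\le\eps .
\]
\end{Lemma}

\begin{proof}
Put $y=\sum_i(|g_i|-\eta-\eps/2)_+$. The bidual of $B$ is a finite sum of algebras $C(X,M_q)$ with $X$ totally disconnected. Evaluation at a point of $X$ restricts on $B$ to a direct sum of irreducible representations. So $y=0$ has a locally constant solution in $B^{**}$, in which the variables from $B_0$ have center-valued trace zero.

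By the bipolar theorem and convexity, this solution is a strong limit of elements $v\in\mc V$. Then $y(v)\to0$ weakly, so $\|\mathbb E\,y(v)\|$ is arbitrarily small for a suitable random $v$. Apply Markov's inequality to the trace of $\rho(y(v))$, using that $\dim\rho$ is bounded.
\end{proof}

\begin{Prop}\label{first}
If $A$ has sublinear growth, then for every $\eta>0$ some $\mc B(\Omega'_n,A/I_n)$ has an admissible section with oscillation at most $\eta$.
\end{Prop}

\begin{proof}
Put $B_n=A/I_n$ and $\delta=n^{-2}$, with $n$ large. By Proposition~\ref{subhom} and the F\o lner criterion of \cite{ST}, there are a finite $\Gamma$-set $X_n$ and a function $u\colon X_n\to\SSS(B_n)$ with $\|\pi(s)\sigma_s(u)-u\|\le\delta$ outside a proportion $1/n$ of $X_n$. Let $\Omega'_n$ be the product of $X_n$, of $\hat\Gamma$, and of the space of independent uniform labels on the vertices and edges of $T$.

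Every element of $\SU(j)$ has a traceless logarithm of norm at most $2\pi$. By Lemma~\ref{select}, we can use the label at $e$ to choose a random $a\in(B_n)_0$ with $\|a\|\le2\pi$ such that, for each irreducible $\rho$, we have $\|\rho(e^{ia}-u)\|\le\delta$ with probability at least $1-\delta$. All probabilities are conditional on the coordinate in $X_n$. Put
\[
\gamma_s(t)=e^{-ia}e^{ith_s}e^{i((1-t)a+t\sigma_s(a))}.
\]
These paths have determinant $1$ in each $\rho$, and their Lipschitz constants are bounded independently of $n$.

Consider the quotient of $B_n$ whose irreducible representations are those with $\|\rho(\gamma_s(1))-1\|\le3\delta$. In each of them, the logarithm of $\rho(\gamma_s(1))$ is traceless, so $\rho(\gamma_s)$ is $6\delta$-close to a loop in some $\SU(j)$. Apply Lemma~\ref{loops}(2) to these loops. Then apply Lemma~\ref{select} in this quotient, with the values of the $k_l$ at the nodes as variables and with $t$ in a fine net. Lift the result to $B_n$. Using the label of the edge $x_s$, we obtain random maps $k_{s,1},\dots,k_{s,m}$, where $m$ does not depend on $n$. Define a section by
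\[
F(x_s(t))=e^{ia}\gamma_s(t)\prod_{l=1}^me^{ik_{s,l}(t)}.
\]
Scaling $a$ and the $k_{s,l}$ gives a homotopy to $w$ that is Lipschitz uniformly in $n$. So $F$ is an admissible section in $\mc B=\mc B(\Omega_n',B_n)$.

Call the edge $x_s$ \emph{bad for $\rho$} if $\|\pi(s)\sigma_s(u)-u\|\le\delta$ but $\|\rho(F(x_s(t))-F(e))\|>2\eta$ for some $t$. Extend this notion equivariantly to all edges. For each $\rho$, an edge is bad with probability at most $3\delta$, and distant edges are independent.

Let $J\subset\mc B$ be the invariant ideal generated by the elements $(|F(x_s(t))-F(e)|-2\eta)_+$. Modulo $J$, the oscillation of $F$ is at most $8\eta$. We claim that $J$ is amenable. It suffices to check \eqref{orient} for $f$ in a dense subset of $J$. Since the exceptional part of $X_n$ is invisible in $\mc B$, we may assume that there is $R$ such that $\rho(f_n)=0$ unless an edge within distance $R$ of $e$ is bad for $\rho$.

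Mark the vertices within distance $R$ of a bad edge. For large $n$, counting paths shows that the marked components are almost surely finite. Orient the edges inside a component towards its barycenter, giving weight $1/2$ in both directions to an edge that contains the barycenter in its interior. Orient the edges leaving a component into it, and give weight $1/2$ to all other edges. Then $\out(p)\le1$ whenever $e$ is marked.

Doing this for a countable faithful family of $\rho$ gives an orientation with values in the center of $\prod_\rho\rho(B_n)$. It satisfies \eqref{orient} with $\eps=0$. Lemma~\ref{compress}, applied to the ranges of the representatives of $f$ and $\mc F$, turns it into an orientation in $\mc B$ satisfying \eqref{orient}. This proves the claim. Theorem~\ref{lifting} now gives oscillation at most $8C_0\eta$, and $\eta$ was arbitrary.
\end{proof}

\subsection{Approximate diagonals}

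For a finite family $x=(x_i)$ of self-adjoint elements with $\sum x_i^2\le1$, put
\[
\Phi_x(b)=\sum_ix_ibx_i,\qquad T_x(b)=(x_jbx_i)_{i,j}.
\]
Given $E\subset\UU(A)$, call $x$ \emph{$(E,\eps)$-invariant} if two conditions hold for each $c\in E$. First, there is a real orthogonal matrix $O$ with
\begin{equation}\label{rot}
\Big\|\sum_i\Big(cx_ic^*-\sum_jO_{ij}x_j\Big)^2\Big\|\le\eps^2 .
\end{equation}
Second, $\Phi_x(cbc^*)$ and $c\Phi_x(b)c^*$ are within $\eps\|b\|$ of $\Phi_x(b)$ for all $b\in A$.

\begin{Lemma}\label{level}
Let $k\ge0$ and $\eps>0$, and let $E\subset\UU(A)$ and $\mc K\subset I_k$ be compact. There is an $(E,\eps)$-invariant family $x$ in $I_k$ such that:
\begin{enumerate}
\item[(a)] $\|\Phi_x(1)b-b\|\le\eps$ for $b\in\mc K$;
\item[(b)] $\|(\tau(x_ix_j))_{i,j}\|\le(k+1)^{-2}$ for all $\tau$;
\item[(c)] $\|\Phi_x(b)\|\le\sup_\tau\|\tau(b)\|+\eps$ for finitely many prescribed matrices $b$ over $A$, where $\Phi_x$ and $\tau$ are applied entrywise.
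\end{enumerate}
\end{Lemma}

\begin{proof}
We use \cite[Corollary 2.3]{Oz2}, which builds on work of Kishimoto--Sakai and Sato. Concatenating and rescaling the columns given there yields a finite family $(a_i)$ in $A$ with the following properties. The sums $\sum a_i^*a_i$ and $\sum a_ia_i^*$ are at most $1$ and as close to $1$ as we wish. For each $c\in E\cup E^*$, the family $(a_ic)$ is as close as we wish to a permutation of $(a_i)$, in both the row and the column norm.

The algebra $I_k^{**}$ has no summand of type $\mathrm I_j$ with $j\le k$. So it contains a unital finite-dimensional subalgebra all of whose blocks have size greater than $k$. By \cite[Lemma 1.1]{HKW}, its inclusion is a strong$^*$ limit of order zero maps $\phi$ into $I_k$. Hence a convex combination $e=\sum\lambda_\phi\phi(1)^2$ acts almost as a unit on all $a_j\mc K$. Let $(y_l)$ be the family of all $(\lambda_\phi/q)^{1/2}\phi(e_{\alpha\beta})$, where $e_{\alpha\beta}$ runs over the matrix units of the blocks $M_q$. Then $\sum y_l^*y_l=\sum y_ly_l^*=e$.

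For fixed $\phi$, these elements are orthogonal in $L^2(A,\tau)$ and have squared norm at most $\lambda_\phi(k+1)^{-2}$. Therefore $\sum_l|\tau(\xi y_l)|^2\le(k+1)^{-2}\|\xi\|_{2,\tau}^2$ for all $\xi\in A$.

Let $x$ consist of the real and imaginary parts of the elements $z_{ilj}=a_i^*y_la_j$, so that $\Phi_x(b)=\frac12\sum(z^*bz+zbz^*)$. Multiplying $(z_{ilj})$ by $c\in E\cup E^*$ on either side almost permutes it, in the row and the column norm. This gives invariance. Property (a) follows from the choice of $e$. Property (b) follows from the last inequality, applied to $a_j\xi a_i^*$ and summed over $i,j$, together with the same bound for the adjoints.

Finally, let $E$ and $\mc K$ increase and let $\eps$ decrease. A point-weak$^*$ limit of the maps $\Phi_x$ is a positive tracial contraction into the center of $A^{**}$. It sends a matrix $b$ to one of norm at most $\sup_\tau\|\tau(b)\|$. By the Hahn--Banach theorem, a convex combination of the $\Phi_x$ satisfies (c). It arises by concatenating families with weights $\sqrt\lambda$, and this preserves the other properties.
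\end{proof}

\begin{Lemma}\label{levels}
Let $k_n\ge0$, let $E_n\subset\UU(A)$ be compact, and let $\mc K_n\subset I_{k_n}$ be compact sets of self-adjoint contractions. There are $(E_n,1/n)$-invariant families $x^n$ in $I_{k_n}$ with the following properties. Let $\Phi=(\Phi_{x^n})$ act on the norm ultrapower $A_{\mc U}$, and let $\mc C$ be the smallest unital $\Phi$-invariant $C^*$-subalgebra of $A_{\mc U}$. For $z\in\mc C$ and sequences $b,b'\in\prod\mc K_n$:
\begin{enumerate}
\item $b$ commutes with the range of $\Phi$, and $\Phi(1)b=b$, $\Phi(bb')=\Phi(b'b)$, $[\Phi(b),\Phi(b')]=0$;
\item if $\sup_\tau|\tau(b_n)|\to0$, then $\Phi(zb)=0$;
\item if $k_n\to\infty$, then $\|T_{x^n}(z_n)\|\to0$ and $\|T_{x^n}(z_nb_n)\|\to0$ along $\mc U$.
\end{enumerate}
\end{Lemma}

\begin{proof}
We take $x^n=n^{-1/2}(x^{(1)},\dots,x^{(n)})$, where the \emph{levels} $x^{(\lambda)}$ are chosen successively by Lemma~\ref{level}. Write $\Phi_\lambda$ for the associated maps. A \emph{monomial} is an element built from $1$ by at most $n$ products and applications of maps $\Phi_\lambda$.

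Fix a finite $1/n$-net in $\mc K_n$. Approximate each of its elements $b$, to within $\sup_\tau|\tau(b)|+1/n$, by a sum of commutators. When choosing level $\lambda$, enlarge $E_n$ so that $\Phi_\lambda$ is almost tracial on $\mc K_n$, and so that its values almost commute with $\mc K_n$, with the entries of these commutators, and with all elements of earlier levels. Require (a) for $\mc K_n$. Require (c) for the elements $mb$ and for the matrices $(mb\,x^{(\kappa)}_ix^{(\kappa)}_j\,bm^*)_{i,j}$, where $\kappa<\lambda$, $m$ is a monomial in the earlier levels, and $b$ is $1$ or lies in the net. Only finitely many data precede level $\lambda$, so its tolerance can be taken so small that all errors below are $O(1/n)$.

Property (1) is then clear. For the last identity, note that $\Phi_\kappa(b)$ and $\Phi_\lambda(b')$ almost commute whenever $\kappa\ne\lambda$.

The algebra $\mc C$ is densely spanned by fixed expressions in $1$, products and $\Phi$. At stage $n$, such an expression is an average of monomials $m$, each involving at most $D$ levels, where $D$ does not depend on $n$. Suppose that level $\lambda$ does not occur in $m$, and pull the outermost subexpressions of level above $\lambda$ to the left. This gives $m\approx m_1m_0$. Here $m_0$ is a monomial in the levels below $\lambda$, and $m_1$ is a contraction that almost commutes with the levels up to $\lambda$.

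Thus $\Phi_\lambda(mb)\approx m_1\Phi_\lambda(m_0b)$. Since $m_0$ almost commutes with the entries of the commutators, $\sup_\tau|\tau(m_0b)|\le\sup_\tau|\tau(b)|+O(1/n)$. Now (2) follows from (c), because the exceptional levels have weight at most $D/n$.

For (3), write $nT_{x^n}(mb)$ as a matrix of blocks $T_{\kappa\lambda}=(x_j^{(\lambda)}mb\,x_i^{(\kappa)})_{i,j}$. We have
\[
T_{\kappa\lambda}T_{\kappa\lambda}^*=\big(\Phi_\lambda(mb\,x_i^{(\kappa)}x_j^{(\kappa)}\,bm^*)\big)_{i,j},
\]
so every block is a contraction. If $\kappa<\lambda$ and $\lambda$ does not occur in $m$, we may replace $m$ by $m_0$. Then (b) and (c) give $\|T_{\kappa\lambda}\|^2\le(k_n+1)^{-2}+O(1/n)$. Taking adjoints treats the case $\kappa>\lambda$. At most $(2D+1)n$ blocks remain. Hence
\[
\|T_{x^n}(mb)\|^2\le n^{-2}\sum_{\kappa,\lambda}\|T_{\kappa\lambda}\|^2\le(k_n+1)^{-2}+O(1/n).\qedhere
\]
\end{proof}

\subsection{Gaussian extensions}\label{gauss}

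Fix $\theta>0$, integers $M$ and $\nu_n$, actions $\Gamma\curvearrowright\Omega_n'$, and measurable maps $O^{s,j}\colon\Omega'_n\to\mathrm O(\nu_n)$ for $s\in S$ and $j\le M$. The kernel $e^{-\theta d}$ on $\Gamma$ is positive definite. Let $\mc H$ be the real Hilbert space spanned by vectors $\delta_\gamma$ with $\langle\delta_\gamma,\delta_{\gamma'}\rangle=e^{-\theta d(\gamma,\gamma')}$. Let $G$ be the standard Gaussian process on $\mc K_n=\mc H\otimes\mathbb R^M\otimes\mathbb R^{\nu_n}$, and let $\Omega_n$ be the product of $\Omega_n'$ with its probability space. Extend the action to $\Omega_n$ by
\[
\sigma_s\big(G(\xi\otimes e_j\otimes e_i)\big)=\sum_lO^{s,j}_{il}\,G(s\xi\otimes e_j\otimes e_l).
\]

Represent $A$ faithfully on a separable Hilbert space $H$, and put $\mc M_n=L^\infty(\Omega_n)\bar\otimes B(H)$. Let $\nabla=(\partial_i)$ be the gradient in the Gaussian variables, $\Delta=\nabla^*\nabla$ the number operator, and $P_t=e^{-t\Delta}$ the Ornstein--Uhlenbeck semigroup. The maps $P_t$ are normal, unital, completely positive and equivariant on $\mc M_n$. They also act on the norm ultraproduct $(\mc M_n)_{\mc U}$.

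Call $a\in(\mc M_n)_{\mc U}$ \emph{Lipschitz} if it has a representative for which $\sum_i|\partial_ia_n|^2$ and $\sum_i|\partial_ia_n^*|^2$ are uniformly bounded. Apply Bessel's inequality and the Gaussian Poincar\'e inequality to the functions $a_n\xi$ and $a_n^*\xi$, for $\xi\in H$. They show that $P_ta$ is always Lipschitz for $t>0$, and that $\|P_t(a^*a)-P_t(a)^*P_t(a)\|=O(t)$ for Lipschitz $a$. Put
\[
\tilde{\mc D}=\{a\in(\mc M_n)_{\mc U}:\lim_{t\to0}\|P_ta-a\|=0\}.
\]
Lipschitz elements are dense in $\tilde{\mc D}$. By the Schwarz inequality, for $a\in\tilde{\mc D}$ we have
\begin{equation}\label{bimod}
\sup_{\|b\|\le1}\|P_t(ab)-aP_t(b)\|\to0\qquad(t\to0),
\end{equation}
and likewise on the right. Hence $\tilde{\mc D}$ is a $C^*$-algebra. The maps $\Theta_t=\frac1t\int_0^tP_u\,du$ send all of $(\mc M_n)_{\mc U}$ into $\tilde{\mc D}$.

In the Hilbert space ultraproduct $(L^2(\Omega_n)\otimes H)_{\mc U}$, let $\mc L$ be the closed span of the sequences of uniformly bounded Wiener chaos degree. It is the closure of the set of sequences with bounded gradient. So it is invariant under Lipschitz elements, and hence under $\tilde{\mc D}$. Let $\tilde J$ be the kernel of the representation of $\tilde{\mc D}$ on $\mc L$. Finally, let $\mc D$ and $J$ be the images in $\mc B(\Omega_n,A)$ of those elements of $\tilde{\mc D}$ and $\tilde J$ that have representatives in $L^\infty(\Omega_n,A)$.

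\begin{Prop}\label{amenable}
The ideal $J\subset\mc D$ is amenable.
\end{Prop}

\begin{proof}
\emph{Step 1: an orientation on the standard bimodule.} The standard form of $\mc M_n$ is $L^2(\Omega_n)\otimes\mathrm{HS}(H)$. Let $\mc X$ be the ultraproduct of these spaces, and let $\mc N$ be the weak closure of $(\mc M_n)_{\mc U}$ on $\mc X$. By \cite{Ray,AH}, $\mc X$ is the standard form of $\mc N$, and $\mc N_*$ is the ultraproduct of the preduals. Let $\mc X_\infty\subset\mc X$ be the orthogonal complement of the sequences of bounded chaos degree. It is a $\Gamma$-invariant $\tilde{\mc D}$-sub-bimodule, and it contains $\tilde J\mc X$.

The Riesz transform $\mc R=\nabla\Delta^{-1/2}$ is an equivariant isometry from $\mc X_\infty$ to the ultraproduct of the spaces $L^2(\mc M_n)\otimes\mc K_n$. We claim that it is $\tilde{\mc D}$-bimodular. Left or right multiplication by a Lipschitz element $a$ has uniformly bounded commutator with $\mathbf D=\left(\begin{smallmatrix}0&\nabla^*\\\nabla&0\end{smallmatrix}\right)$. Put $\phi=\frac2\pi\arctan$. The Fourier transform of $\phi'$ is integrable, so $\|[\phi(\mathbf D/K),a]\|=O(1/K)$. On $\mc X_\infty$, the operator $\phi(\mathbf D/K)$ equals $\mc R$ for every $K$. This proves the claim.

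Since $\mc R$ lowers the degree by one, we can iterate it. For every $q$ we obtain an equivariant bimodular isometry from $\mc X_\infty$ to the ultraproduct of the spaces $L^2(\mc M_n)\otimes\mc K_n^{\otimes q}$. For large $q$, the total set of vectors $\delta_{\gamma_1}\otimes\dots\otimes\delta_{\gamma_q}$ has summable matrix coefficients. So $\mc H^{\otimes q}$ embeds into a multiple of $\ell^2(\Gamma)$.

On $\ell^2(\Gamma)$, the projections onto the half-trees beyond the directed edges form an orientation with $\out\le1$. Compress it to $\mc H^{\otimes q}$, pull it back to $\mc X_\infty$, and extend it by $1/2$ on the complement. We get an equivariant orientation $\hat p$ in $B(\mc X)$ that commutes with both actions of $\tilde{\mc D}$. It satisfies $f^*(\out(\hat p)-1)f\le0$ for all $f\in\tilde J$.

\emph{Step 2: an orientation in $\mc N$.} Let $\mc P\subset\mc N$ be the weak closure of $\tilde{\mc D}$. Let $\mc N'$ be the ultrapower of $\mc N$, again in the sense of \cite{Ray}. Its standard form is $\mc X_{\mc U}$. Each $\Theta_t$ extends to a normal map $\mc N\to\mc P$. The adjoint of $\mu\mapsto(\mu\circ\Theta_{1/i})_i$ is a normal, equivariant, unital completely positive map $\Theta\colon\mc N'\to\mc P$ that fixes $\tilde{\mc D}$.

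The support $z$ of $\Theta$ is invariant and commutes with $\tilde{\mc D}$. The map $\Theta$ identifies the weak closure of $\tilde{\mc D}z$ with $\mc P$, and thereby becomes a faithful normal conditional expectation on $z\mc N'z$. Hence $\mu^{1/2}\mapsto(\mu\circ\Theta)^{1/2}$ embeds $L^2(\mc P)$ equivariantly into $\mc X_{\mc U}$ as a $\tilde{\mc D}$-sub-bimodule. The compression of $\hat p$ to $L^2(\mc P)$ commutes with the left and right actions of $\mc P$, so it lies in the center of $\mc P$. Thus, for $\mc F\subset\tilde{\mc D}$ and $f\in\tilde J$, the conditions \eqref{orient} have a solution in $\mc N$ with $\eps=0$.

\emph{Step 3: an orientation in $\mc D$.} The conditions \eqref{orient} are convex and weak$^*$ closed in the variables $p(x_s)$, which range over a weak$^*$ compact convex set. Suppose that for some $\eps>0$ they had no solution in $\mc M_n$, for $\mc U$-almost all $n$. The Hahn--Banach theorem would give normal functionals of norm one separating the two sides by $\eps$. Their ultraproduct would contradict Step~2, by Kaplansky's theorem. So \eqref{orient} has a solution $p$ in $(\mc M_n)_{\mc U}$ for every $\eps>0$.

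By \eqref{bimod}, $\Theta_t(p)$ is a solution in $\tilde{\mc D}$ with $2\eps$ in place of $\eps$, for small $t$. Now let $\mc F$ and $f$ be $A$-valued. Their $n$-th representatives take values in a compact set, outside a set of measure $1/n$. Choose $\kappa_n$ for this compact set by Lemma~\ref{compress}, with tolerance $1/n$, and apply it pointwise to $\Theta_t(p)$. The maps $\kappa_n$ commute with $\Gamma$ and with the semigroup, so the result is the required orientation in $\mc D$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{criterion}]
Suppose that $\UU_0(A)$ is amenable. It is dense in $\UU(A^{**})$ in the ultraweak topology, so $A^{**}$ is injective \cite{dlH} and $A$ is nuclear. It also fixes a state on each non-zero quotient, and such a state is tracial.

For the converse we verify the hypothesis of Lemma~\ref{folner}. Let $0<\eta\le1$.

\emph{Step 1: a normal form.} Lift the section of Proposition~\ref{first} to an admissible section $F$ in $\mc B'=\mc B(\Omega_n',A)$. Let $\mc I$ be the kernel of $\mc B'\to\mc B(\Omega_n',A/I_n)$. Its elements have representatives with finite range in $I_n$. Modulo $\mc I$, the path $F(e)^*F(x_s(t))$ stays within $\eta$ of $1$. After deforming the edge paths with fixed endpoints, we may therefore assume
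\begin{equation}\label{normal}
F(x_s(t))=F(e)\,e^{itb_s}c_s(t),\qquad c_s(t)=e^{itr_{s,1}}\cdots e^{itr_{s,m}},
\end{equation}
with self-adjoint $r_{s,l}\in\mc I$ and $\|b_s\|\le2\eta$.

Next we remove the traces of the $r_{s,l}$. Take a separable $\Gamma$-subalgebra containing all these elements and a homotopy from $w$ to $F$. Apply Lemma~\ref{levels} with $k_n=0$ to the values of representatives of a dense sequence of its self-adjoint contractions. Acting pointwise, the resulting maps define an equivariant linear contraction $\zeta$ on this subalgebra. It is tracial, it maps elements of $\mc I$ into $\mc I$, and its values commute with each other and with the subalgebra. We have $\zeta(h_s)=0$. Moreover, $r_{s,l}-\zeta(r_{s,l})$ has representatives on whose values all tracial states tend to $0$ uniformly.

The homotopy traces out a path from $1$ to $F(e)$. Write it, up to homotopy, as $\prod_l\ee(y_l)$, and put $y=\sum_ly_l$. The determinant associated with $\zeta$ is homotopy invariant \cite{HS}. Applied to the square over $x_s$, this gives
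\[
\zeta\Big(b_s+\sum_lr_{s,l}\Big)=\sigma_s(\zeta(y))-\zeta(y).
\]
Multiply $F(x_s(t))$ by $\exp\big(-i(1-t)\zeta(y)-it\sigma_s(\zeta(y))\big)$. The result is an admissible section of the form \eqref{normal}, with $b_s-\zeta(b_s)$ and $r_{s,l}-\zeta(r_{s,l})$ in place of $b_s$ and $r_{s,l}$. So we may assume that $\|b_s\|\le4\eta$, and that the $r_{s,l}$ have representatives with finite range in $I_n$ whose traces tend to $0$ uniformly.

\emph{Step 2: Gaussian unitaries.} Let $M$ be large and put $c_{s,j}(t)=c_s(t(1-j/M))$. Let $E_n$ be the set of values of the $c_{s,j}(1)$. The elements $-itc_s'(u)c_s(u)^*$, for $t,u\in[0,1]$, are bounded by some $\Lambda$. Their values form compact subsets of $I_n$ with traces tending to $0$. Apply Lemma~\ref{levels}, with $k_n=n$, to $E_n$ and to these sets divided by $\Lambda$. This gives families $x^n=(x_i)_{i\le\nu_n}$, a map $\Phi$ and an algebra $\mc C$.

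Let $O^{s,j}$ be the matrix given by \eqref{rot} for $c_{s,j}(1)$. Form the Gaussian extension of Section~\ref{gauss} with a small $\theta$. For $\xi\in\mc H\otimes\mathbb R^M$ put
\[
W(\xi)=\sum_iG(\xi\otimes e_i)\,x_i,\qquad W_j=W(\delta_e\otimes e_j).
\]
The resolvents of $W_j$ lie in $\tilde{\mc D}$. Indeed, $P_t$ replaces $W_j$ by $\lambda W_j+\mu W_j'$ and averages over the independent copy $W_j'$, where $\lambda=e^{-t}$ and $\mu=(1-\lambda^2)^{1/2}$. Since $\mathbb E\,W_j'^2\le1$, the resolvent identity and the Schwarz inequality show that $(W_j\pm i)^{-1}$ changes by $O(\mu+1-\lambda)$. So $f(W_j)\in\tilde{\mc D}$ for a real function $f\in C_c(\mathbb R)$ with $f(t)=t$ on $[-2,2]$.

Put $v_j=e^{if(W_j)}$. Abbreviating $c=c_{s,j}$, put
\[
v_{s,j}(t)=\exp\Big(i\,c(t)^*\big[(1-t)f(W_j)+t\,c(1)\sigma_s(f(W_j))c(1)^*\big]c(t)\Big).
\]
This path runs from $v_j$ to $\sigma_s(v_j)$. Hence
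\[
F'(x_s(t))=F(x_s(t))\,v_{s,1}(t)\cdots v_{s,M}(t)
\]
defines a section in $\mc D$. Scaling the exponents shows that it is admissible. We estimate its oscillation modulo $J$ by computing on $\mc L$.

\emph{Step 3: Fock relations.} Write $W(\xi)=\ell(\xi)+\ell(\xi)^*$, where $\ell(\xi)=\sum_ia_i(\xi)^*\otimes x_i$ and $a_i(\xi)$ is the annihilation operator of $\xi\otimes e_i$. For a coefficient $b$ that does not depend on the Gaussian variables, the canonical commutation relations give
\[
\ell(\xi)^*b\,\ell(\xi')=\langle\xi,\xi'\rangle\Phi(b)+\sum_{i,j}a_i(\xi')^*a_j(\xi)\otimes x_jbx_i .
\]
On chaos of degree at most $q$, the last sum has norm at most $q\|\xi\|\|\xi'\|\|T_{x^n}(b)\|$. Let $R$ be any of the elements $-itc_s'(u)c_s(u)^*$, and put $\ell_j=\ell(\delta_e\otimes e_j)$. By Lemma~\ref{levels}, on $\mc L$ we have $\|\ell(\xi)\|\le\|\xi\|$ and, for $z,z'\in\mc C$,
\begin{equation}\label{fock}
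\ell_i^*z\ell_j=\delta_{ij}\Phi(z),\qquad\ell_i^*zRz'\ell_j=0,\qquad zR=Rz,\qquad\Phi(1)R=R .
\end{equation}
In particular $\|W(\xi)\|\le2\|\xi\|$ on $\mc L$, and $v_j$ acts as $\exp(i(\ell_j+\ell_j^*))$.

By \eqref{rot} and the definition of the action, $c_{s,j}(1)\sigma_s(W_j)c_{s,j}(1)^*-W(\delta_s\otimes e_j)$ has norm at most $2\sqrt{q+1}/n$ on chaos of degree at most $q$. So it vanishes on $\mc L$. Since $\|\delta_s-\delta_e\|^2\le2\theta$, we get on $\mc L$
\begin{equation}\label{drift}
\|v_{s,j}(t)-c_{s,j}(t)^*v_jc_{s,j}(t)\|\le2\sqrt{2\theta}.
\end{equation}

\emph{Step 4: averaging.} Let $p_j$ be the projection onto the closed span of $\mc C\ell_j\mc L$. By \eqref{fock}, these projections are orthogonal and commute with $\mc C$, and their sum $p$ satisfies $pRp=0$.

Expanding the exponential and using \eqref{fock}, we find $(1-p_j)v_j(1-p_j)=\alpha(1-p_j)$, where $\alpha\in\mc C$ does not depend on $j$. The term of order $2k$ in $\alpha$ is a sum of at most $C_k$ contractions divided by $(2k)!$, where $C_k$ is the Catalan number. The terms of odd order vanish. So $\|\alpha-1+\Phi(1)/2\|\le1/10$, and hence $\|R\alpha^k\|\le(3/5)^k\Lambda$.

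If $\psi\perp p_j\mc L$, then $v_j\psi\in\alpha\psi+p_j\mc L$. By induction,
\[
(1-p)v_{i+1}\cdots v_j(1-p)=\alpha^{j-i}(1-p)\qquad(i\le j).
\]
Let $R_1,\dots,R_M$ be elements of the form $R$. Put $w_j=v_1\cdots v_j$ and $Y_j=w_{j-1}(1-p)R_j$. Then $\|Y_i^*Y_j\|\le(3/5)^{|i-j|}\Lambda^2$. Therefore $\|\sum_jY_jZ_j\|\le2\Lambda\sqrt M$ for any contractions $Z_j$. Since $R_j=(1-p)R_j+((1-p)R_jp)^*$, it follows that
\[
\Big\|\sum_{j\le K}w_{j-1}R_jw_{j-1}^*\Big\|\le4\Lambda\sqrt M\qquad(K\le M).
\]

Now apply Lemma~\ref{telescope} to the path $u\mapsto c_s(tu)$, and use \eqref{normal} and \eqref{drift}. On $\mc L$, and hence in $\mc D/J$,
\[
\|F'(x_s(t))-F'(e)\|\le4\eta+CM^{-1/2}+2M\sqrt{2\theta},
\]
where $C$ depends only on the paths $c_s$. Choosing first $M$ and then $\theta$, we make this at most $5\eta$. Then $F'$ has oscillation at most $20\eta$ modulo $J$. By Proposition~\ref{amenable} and Theorem~\ref{lifting}, $\mc B(\Omega_n,A)$ has an admissible section with oscillation at most $20C_0\eta$. Lemma~\ref{folner} completes the proof.
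\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\UU(M_n(A))$ is amenable, then $A$ is nuclear by \cite{Pat}. Conversely, let $A$ be nuclear of stable rank $r$. It is a directed union of separable unital nuclear subalgebras of stable rank at most $r$ \cite[II.8.5]{Bla}, so we may assume that $A$ is separable.

Every non-zero quotient of $A$ has finite stable rank, so no matrix algebra over it is properly infinite \cite{Ri1}. It therefore has a normalized quasitrace \cite{BH}, which is a trace \cite{Haa}. Thus $A$ and $M_n(A)$ have the QTS property. By Theorems~\ref{growth} and~\ref{criterion}, $\UU_0(M_n(A))$ is amenable. Since $n\ge r$, the group of components of $\UU(M_n(A))$ is $K_1(A)$ \cite[Section 2]{Ri2}, which is abelian. Hence $\UU(M_n(A))$ is amenable.
\end{proof}

\section{Examples and remarks}\label{exrem}

\subsection{Examples}

By Theorem~\ref{main}, the following algebras have amenable unitary group, and hence are strongly amenable.
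\begin{enumerate}
\item Crossed products $C(X)\rtimes\mathbb Z^d$ of free minimal actions on compact metrizable spaces. They have stable rank one by Li and Niu \cite{LN}. Among them are the non-$\mc Z$-stable examples of Giol and Kerr \cite{GK}.
\item Simple unital AH-algebras with diagonal connecting maps, with no restriction on dimension growth \cite{EHT}.
\item Simple, unital, finite, nuclear, $\mc Z$-stable algebras, which have stable rank one by R\o rdam \cite{Ror}. So the UCT and the condition on $K_0$ can be dropped from the main theorem of \cite{AST}, and the uniform $2$-norm in \cite{Oz2} can be replaced by the norm.
\end{enumerate}

\subsection{Further directions}

We have not proved Conjecture~\ref{conj} for algebras of arbitrary stable rank. Theorem~\ref{criterion} does show where a counterexample would have to come from. Suppose that $A$ is separable, unital and nuclear with the QTS property, and that $\UU(A)$ is not amenable. Then either the discrete group $\UU(A)/\UU_0(A)$ is not amenable, or some finite set of traceless self-adjoint elements generates words whose length $|\cdot|$ grows linearly. We do not know whether the second alternative can occur. Apart from providing traces, finite stable rank was used for the identity component only in Lemma~\ref{schur}. A bound linear in $m$ in that lemma, valid without a stable rank hypothesis, would exclude this alternative.

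\end{document}
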